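\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\covol}{covol}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
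\newcommand{\calP}{\mathcal P}
\newcommand{\calT}{\mathcal T}
\newcommand{\calX}{\mathcal X}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title[Generic spectral rigidity]
{Periodic Schr\"odinger operators are generically determined by their lowest band}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic real periodic potential $V$ on $\R^d$, $d\ge2$, is determined, up to translation and inversion, by the Taylor series of the lowest Bloch band of $-\Delta+V$ at the bottom of the spectrum. It is also determined by the Bloch eigenvalues at one quasimomentum, which can be almost any point for an arbitrary lattice, and any point for a generic lattice. Uniqueness holds among all bounded potentials, and the exceptions have infinite codimension. This solves the generic uniqueness problem for Floquet isospectral potentials in every dimension $d\geq2$ and for every lattice.
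\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Fix a lattice $\Gamma$ of full rank in $\R^d$, $d\geq2$, and write
\[
 \Gamma^*=\{\xi\in\R^d:\xi\cdot\Gamma\subset2\pi\mathbb Z\},\qquad
 \T=\R^d/\Gamma,\qquad \T_*=\R^d/\Gamma^*.
\]
A \emph{potential} is a real-valued function $V\in L^\infty(\T)$. The band functions of $H_V=-\Delta+V$ are the eigenvalues
\[
 E_1(V,k)\leq E_2(V,k)\leq\cdots,\qquad k\in\T_*,
\]
of the operator $H_V(k)=(-i\nabla+k)^2+V$ on $L^2(\T)$. The lowest band $E_1(V,\cdot)$ is analytic near $k=0$, where it attains the bottom of the spectrum. We write
\begin{equation}
\label{eq:congruent}
 W\simeq V\quad\text{if}\quad W(x)=V(\pm x+x_0)\ \text{ for some $x_0\in\R^d$ and some sign}.
\end{equation}
Such potentials have the same band functions. The inverse problem of Floquet theory asks for the converse. The converse is false in dimension one, where isospectral sets are tori, typically of infinite dimension \cite{MT}. It therefore fails in every dimension for potentials that depend on one variable. We show that for $d\geq2$ such failures are exceptional, and that a small part of the band structure already suffices.

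Let $\calX=C^r(\T;\R)$, where $r\in\{0,1,2,\dots,\infty\}$ is fixed. The lattice has \emph{simple length spectrum} if $|\gamma|=|\gamma'|$ implies $\gamma'=\pm\gamma$ for $\gamma,\gamma'\in\Gamma$. Almost every lattice has this property.

\begin{theorem}
\label{thm:main}
Let $d\geq2$ and let $\Gamma$ be arbitrary.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=3em]
\item There is a residual set $\calG\subset\calX$ with the following property. If $V\in\calG$, and $W$ is any potential such that $E_1(W,\cdot)$ and $E_1(V,\cdot)$ have the same Taylor series at $k=0$, then $W\simeq V$.
\item There is a set $\calK\subset\T_*$ of full measure, equal to $\T_*$ if $\Gamma$ has simple length spectrum, and for each $k\in\calK$ a residual set $\calG_k\subset\calX$, with the following property. If $V\in\calG_k$, and $W$ is any potential such that $E_n(W,k)=E_n(V,k)$ for all $n$, then $W\simeq V$.
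\item For every compact metric space $Z$, the continuous families $Z\to\calX$ all of whose members lie in $\calG$ form a residual subset of $C(Z,\calX)$. The same holds for each $\calG_k$.
\end{enumerate}
\end{theorem}

In particular, a generic potential is determined by its Floquet spectrum up to the symmetries \eqref{eq:congruent}. This is the generic form of the rigidity problem going back to Eskin--Ralston--Trubowitz \cite{ERT1,ERT2}. By part~(ii) with $k=0$, one can hear a generic potential on almost every flat torus. Part~(iii) says that the exceptions have infinite codimension: a generic family with finitely many parameters contains none. The theorem does not describe the exceptional set, and it leaves open the case $k=0$ for lattices such as $\mathbb Z^d$.

Part~(i) also concerns band edges. Tao--Yang \cite{TY} proved that the quadratic term of a band function at a gap edge, the inverse effective mass, is generically nondegenerate. Part~(i) shows that at the lowest edge the full Taylor series generically determines the crystal. The same is true at every simple edge whenever the Bloch varieties are irreducible; see Remark~\ref{rem:edges}.

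\vspace{1.5mm}
\noindent\textbf{Proof idea and structure of the paper.}
Consider the potentials $V$ such that every isospectral $W$ with $\|W\|_\infty\leq M$ is within $1/M$ of a translate of $V(\pm x)$. They form an open set by compactness, so the problem is to prove density. We do not try to solve the spectral identities for a given potential. Instead we perturb the potential so that a few of these identities become equality cases of the triangle inequality.

Two kinds of invariants are used, both attached to a line $\ell$ in $\Gamma^*$. The first are the Korteweg--de Vries integrals of the part of $V$ with frequencies on $\ell$. The second is a weighted sum of triple products
\begin{equation}
\label{eq:triple}
 B_V(\xi,\eta)=\Re\bigl(\wh V(\xi)\wh V(\eta)\overline{\wh V(\xi+\eta)}\bigr)
\end{equation}
with one frequency on $\ell$. They are defined in Section~\ref{sec:invariants}, and extracted from the lowest band in Section~\ref{sec:band} and from a single fiber in Section~\ref{sec:fiber}.

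In Section~\ref{sec:waves} we add weak short waves to a trigonometric polynomial $U$. The first invariants force every isospectral $W$ to contain the same waves, with unknown phases. The second invariant, on the line of one wave, then reduces to the interference of this wave with the others through the Fourier coefficients of $U$. We use two configurations in Section~\ref{sec:phases}.
\begin{enumerate}
\item Two waves whose frequencies differ by $a$. If their phases make the interference maximal, then $|\wh W(a)|\geq|\wh U(a)|$. Parseval's identity turns all these inequalities into equalities.
\item Three waves whose frequencies differ by $\xi$, $\eta$ and $\xi+\eta$. Maximal interference at the middle wave locks the unknown phases, and the last wave then gives $B_W(\xi,\eta)=B_U(\xi,\eta)$.
\end{enumerate}
For a dense set of $U$, these moduli and triple products determine $U$. Section~\ref{sec:proof} completes the proof.

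\vspace{1.5mm}
\noindent\textbf{Related work.}
Eskin--Ralston--Trubowitz \cite{ERT1,ERT2} introduced the decomposition into directional components, the use of the wave trace for lattices with simple length spectrum, and both kinds of invariants used here. They proved rigidity for certain classes of analytic potentials. For further results in this direction, see Guillemin \cite{Gu} and Gordon--Kappeler \cite{GK}. The closest results to ours are those of Waters \cite{Wa}, who found a dense class of Floquet rigid potentials in dimension two under assumptions on the lattice, and of Veliev \cite{Ve}, who reconstructed a dense class of trigonometric polynomials in dimension three, with uniqueness within a restricted class of potentials. To our knowledge, uniqueness on a residual set in every dimension and for every lattice was not known, even when all the band functions are given. In the discrete setting, generic uniqueness is due to Kappeler \cite{Ka}, while rigidity can fail at a fixed energy in dimension two \cite{BFL}.

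Compactness of isospectral sets was studied by Br\"uning \cite{Br} and Donnelly \cite{Do}. The large drift limit in Lemma~\ref{lem:first} is in the spirit of \cite{BHN}. The continuation of $E_1$ to imaginary quasimomenta is, up to sign, the effective Hamiltonian of a viscous Hamilton--Jacobi equation, so part~(i) also gives generic uniqueness in an inverse homogenization problem of the type studied by Luo--Tran--Yu \cite{LTY}. Triple products are the classical structure invariants of crystallography \cite{HK}, and reference waves are borrowed from holography. The scheme of proving openness by compactness and density by a designed perturbation is the one used for band edges in \cite{KR,TY}. The new ingredient is the extremal argument of Sections~\ref{sec:waves}--\ref{sec:phases}.

\section{Directional components and spectral invariants}
\label{sec:invariants}

Integrals over tori use the normalized measure, $\|\cdot\|$ is the $L^2$ norm, and $\wh V(\xi)=\int Ve^{-i\xi\cdot x}$. A \emph{line} is a one-dimensional subspace $\ell$ spanned by a vector of $\Gamma^*$, and $b_\ell$ denotes a primitive vector of $\Gamma^*$ on it. For a line $\ell$ and $\omega\in\R^d$, set
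\[
 V_\ell=\sum_{\xi\in\ell\cap\Gamma^*,\ \xi\neq0}\wh V(\xi)e^{i\xi\cdot x},\qquad
 V^\omega=\sum_{\xi\in\omega^\perp\cap\Gamma^*}\wh V(\xi)e^{i\xi\cdot x},\qquad
 \calL(V)=\{\ell:V_\ell\neq0\}.
\]
The decomposition $V=\wh V(0)+\sum_\ell V_\ell$ is orthogonal. The function $V^\omega$ is an average of translates of $V$, and $\wh V(0)+V_\ell=V^\omega$ for almost every $\omega\perp\ell$. Hence these operations do not increase $L^\infty$ or $C^s$ norms. We also regard $V_\ell$ as a function of $y=x\cdot b_\ell/|b_\ell|$ on the circle of length $2\pi/|b_\ell|$. For a smooth function $q$ on a circle, put
\begin{equation}
\label{eq:KdV}
 I_0(q)=\int q^2,\quad I_1(q)=\int (q')^2+2q^3,\quad
 I_2(q)=\int (q'')^2+10q(q')^2+5q^4 .
\end{equation}

Let $V$ be smooth and $\gamma\in\Gamma\setminus\{0\}$. Let $\chi_\gamma$ be the smooth solution of $\gamma\cdot\nabla\chi_\gamma=V-V^\gamma$ with $(\chi_\gamma)^\gamma=0$, and define
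\[
 J_\gamma(V)=\int\bigl(V^\gamma-\wh V(0)\bigr)|\nabla\chi_\gamma|^2 .
\]
Suppose that $\calL(V)$ is finite and $\ell\in\calL(V)$. We call $\omega\perp\ell$ \emph{admissible} if it is orthogonal to no other line of $\calL(V)$, and we then set
\begin{equation}
\label{eq:J}
 J_{\ell,\omega}(V)=\sum_{\ell',\ell''\in\calL(V)\setminus\{\ell\}}
 \frac{b_{\ell'}\cdot b_{\ell''}}{(b_{\ell'}\cdot\omega)(b_{\ell''}\cdot\omega)}
 \int V_\ell V_{\ell'}V_{\ell''}.
\end{equation}
If $\gamma\in\Gamma$ is admissible, then $J_\gamma(V)=J_{\ell,\gamma}(V)$. The right side of \eqref{eq:J} is continuous and homogeneous in $\omega$, and $\Gamma\cap\ell^\perp$ is a lattice in $\ell^\perp$. Thus the values at admissible lattice vectors determine all the others.

For smooth $V$ and $\gamma\in\Gamma$, define the coefficients $A_j(V,\gamma)$ by the expansion of the heat kernel on $\R^d$,
\[
 \int_\T e^{-tH_V}(x+\gamma,x)\,dx\sim
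 (4\pi t)^{-d/2}e^{-|\gamma|^2/4t}\sum_{j\geq0}A_j(V,\gamma)t^j,\qquad t\to0 .
\]
The Feynman--Kac formula for the Brownian bridge shows that $\sum_jA_j(V,\gamma)t^j$ is the formal power series
\begin{equation}
\label{eq:FK}
 \sum_{m\geq0}\frac{(-t)^m}{m!}\sum_{\xi_1+\dots+\xi_m=0}\prod_{\mu}\wh V(\xi_\mu)
 \int_{[0,1]^m}e^{\,i\sum_\mu s_\mu\xi_\mu\cdot\gamma\,+\,t\sum_{\mu<\nu}\xi_\mu\cdot\xi_\nu\,g(s_\mu-s_\nu)}\,ds,
\end{equation}
where $g$ is the $1$-periodic function equal to $s(1-s)$ on $[0,1]$. For $\theta\in2\pi\mathbb Z\setminus\{0\}$ we have $\int_0^1ge^{i\theta s}ds=-2\theta^{-2}$ and $\int_0^1g^2e^{i\theta s}ds=-24\theta^{-4}$. Hence, if $\wh V(0)=0$ and $\gamma\neq0$,
\begin{equation}
\label{eq:A234}
\begin{aligned}
 A_2(V,\gamma)&=A_2(V^\gamma,0)=\tfrac12\|V^\gamma\|^2,\\
 A_3(V,\gamma)&=A_3(V^\gamma,0)+\sum_{\ell\not\perp\gamma}\frac{|b_\ell|^2\|V_\ell\|^2}{(b_\ell\cdot\gamma)^2},\\
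 A_4(V,\gamma)&=A_4(V^\gamma,0)-J_\gamma(V)-6\sum_{\ell\not\perp\gamma}\frac{|b_\ell|^4\|V_\ell\|^2}{(b_\ell\cdot\gamma)^4}.
\end{aligned}
\end{equation}
Moreover, $A_2(V_\ell,0)$, $A_3(V_\ell,0)$ and $A_4(V_\ell,0)$ are equal to $\frac12I_0(V_\ell)$, $-\frac1{12}I_1(V_\ell)$ and $\frac1{120}I_2(V_\ell)$.

The next lemma is standard, and holds also for $d=1$.

\begin{lemma}
\label{lem:heat}
Let $V,W$ be potentials such that $E_n(V,k)=E_n(W,k)$ for some $k$ and all $n$. Then $\wh V(0)=\wh W(0)$ and $\|V\|=\|W\|$. If $V$ is smooth, then $W$ is smooth, $A_j(V,0)=A_j(W,0)$ for all $j$, and $\|W\|_{H^s}$ is bounded in terms of $\Gamma$, $s$ and upper bounds for $\|W\|_\infty$ and $\|V\|_{C^s}$.
\end{lemma}

\begin{proof}
The heat traces of $H_W(k)$ and $H_W(0)$ differ by $O(e^{-c/t})$. By Duhamel's formula, the latter is
\[
 \covol(\Gamma)(4\pi t)^{-d/2}\bigl(1-t\wh W(0)+\tfrac12t^2\|W\|^2+o(t^2)\bigr).
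\]
This gives the first claim. Smith \cite{Sm} proved that a bounded real potential on a compact Riemannian manifold is smooth if its heat trace, multiplied by $t^{d/2}$, has a full asymptotic expansion in integer powers of $t$. (For $d=1$, take the product with a circle.) Thus $W$ is smooth if $V$ is, and the coefficients $A_j(\cdot,0)$ agree.

By \eqref{eq:FK}, $A_{s+2}(W,0)$ is a nonzero multiple of $\sum_\xi|\xi|^{2s}|\wh W(\xi)|^2$, plus integrals of products of $m\geq3$ factors $\partial^\alpha W$ containing $2\nu$ derivatives in total, where $\nu=s+2-m<s$. After integration by parts, no factor carries more than $\nu$ derivatives. By the H\"older and Gagliardo--Nirenberg inequalities, each such integral is at most $C\|W\|_\infty^{m-2}\|W\|_{H^\nu}^2$. The bound follows by induction on $s$.
\end{proof}

We treat parts (i) and (ii) of Theorem~\ref{thm:main} together. From now on, $W\sim V$ denotes one of the following two relations.
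\begin{enumerate}[leftmargin=3em]
\item[(L)] $E_1(W,\cdot)$ and $E_1(V,\cdot)$ have the same Taylor series at $0$.
\item[(F)] $E_n(W,k)=E_n(V,k)$ for all $n$. Here $k$ is a fixed point of the set $\calK$ defined in Section~\ref{sec:fiber}.
\end{enumerate}
The following proposition contains all that we need to know about them.

\begin{proposition}
\label{prop:invariants}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=3em]
\item If $W\sim V$, then $\wh W(0)=\wh V(0)$ and $\|W\|=\|V\|$.
\item If $V_j\to V$ uniformly, $W_j\sim V_j$ and $\|W_j\|_\infty\leq M$, then a subsequence of $W_j$ converges in $L^2$ to a potential $W\sim V$ with $\|W\|_\infty\leq M$.
\item If $V$ is a trigonometric polynomial and $W\sim V$, then $W$ is smooth and
\[
 I_j(W_\ell)=I_j(V_\ell)\qquad\text{for $j=0,1,2$ and every line }\ell .
\]
In particular, $\calL(W)=\calL(V)$. The norm $\|W_\ell\|_{H^s}$ is bounded in terms of $\Gamma$, $\ell$, $s$ and upper bounds for $\|W\|_\infty$ and $\|V\|_{C^s}$.
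\item In the situation of \textup{(c)}, $J_{\ell,\omega}(W)=J_{\ell,\omega}(V)$ for every $\ell\in\calL(V)$ and every admissible $\omega$.
\end{enumerate}
\end{proposition}

For (b), it is enough to check that a weak-$*$ limit $W$ of $W_j$ satisfies $W\sim V$. Indeed, (a) then gives $\|W_j\|=\|V_j\|\to\|V\|=\|W\|$, so the convergence is strong.

\section{Invariants of the lowest band}
\label{sec:band}

In this section we prove Proposition~\ref{prop:invariants} for the relation (L). For $\tau\in\R^d$, consider
\[
 L_{V,\tau}=-\Delta-2\tau\cdot\nabla+V=H_V(-i\tau)+|\tau|^2
\]
on $\T$. By the Krein--Rutman theorem, exactly one eigenvalue $\Lambda_V(\tau)$ has a nonnegative eigenfunction. This eigenvalue is algebraically simple, the corresponding eigenfunctions of $L_{V,\tau}$ and of its adjoint are strictly positive, and $|\Lambda_V(\tau)|\leq\|V\|_\infty$. Thus $\Lambda_V$ is real analytic on $\R^d$. Near $\tau=0$ it equals $E_1(V,-i\tau)+|\tau|^2$, so (L) is equivalent to
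\begin{equation}
\label{eq:Lambda}
 \Lambda_W=\Lambda_V\quad\text{on }\R^d .
\end{equation}

\begin{lemma}
\label{lem:first}
For every potential $V$ and all $\omega,\sigma\in\R^d$, we have $\Lambda_V(s\omega+\sigma)\to\Lambda_{V^\omega}(\sigma)$ as $s\to\infty$. If $V_j\to V$ weak-$*$ in $L^\infty$, then $\Lambda_{V_j}\to\Lambda_V$ pointwise.
\end{lemma}

\begin{proof}
A positive eigenfunction $\varphi$ of $L_{V,\tau}$ with $\|\varphi\|=1$ satisfies
\[
 \|\nabla\varphi\|^2=\int(\Lambda_V(\tau)-V)\varphi^2\leq2\|V\|_\infty .
\]
In both cases we may therefore pass to a subsequence along which the eigenvalues converge to some $\Lambda$, and the eigenfunctions converge in $L^2$ to some $\varphi\geq0$ with $\|\varphi\|=1$. In the second case we can pass to the limit in the equation, so $\Lambda=\Lambda_V(\tau)$.

In the first case, dividing the equation by $s$ gives $\omega\cdot\nabla\varphi=0$. Testing it against smooth functions $\psi$ with $\omega\cdot\nabla\psi=0$ removes the large drift, and gives $L_{V^\omega,\sigma}\varphi=\Lambda\varphi$ in the limit. Hence $\Lambda=\Lambda_{V^\omega}(\sigma)$.
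\end{proof}

\begin{lemma}
\label{lem:second}
Let $V$ be smooth, $\gamma\in\Gamma\setminus\{0\}$ and $\sigma\in\R^d$. Let $\varphi,\varphi^*$ be the positive eigenfunctions of $L_{V^\gamma,\sigma}$ and its adjoint, with $\int\varphi\varphi^*=1$. Then
\begin{equation}
\label{eq:second}
 \Lambda_V(s\gamma+\sigma)=\Lambda_{V^\gamma}(\sigma)-\frac1{4s^2}\int\varphi\varphi^*|\nabla\chi_\gamma|^2+O(s^{-3}).
\end{equation}
\end{lemma}

\begin{proof}
Write $\chi=\chi_\gamma$, $L_0=L_{V^\gamma,\sigma}$, $\Lambda_0=\Lambda_{V^\gamma}(\sigma)$ and $\partial_\gamma=\gamma\cdot\nabla$. By uniqueness, $\partial_\gamma\varphi=\partial_\gamma\varphi^*=0$. We compute
\[
 e^{-\chi/2s}L_{V,s\gamma+\sigma}e^{\chi/2s}=-2s\partial_\gamma+L_0+s^{-1}K_1+s^{-2}K_2,
\]
where $K_1=-\nabla\chi\cdot\nabla-\frac12\Delta\chi-\sigma\cdot\nabla\chi$ and $K_2=-\frac14|\nabla\chi|^2$. Put $\Lambda_2=\int\varphi^*K_2\varphi$. We seek smooth real functions $\psi_2,\psi_3$ with
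\[
 2\partial_\gamma\psi_2=K_1\varphi,\qquad
 2\partial_\gamma\psi_3=(L_0-\Lambda_0)\psi_2+(K_2-\Lambda_2)\varphi .
\]
The first equation is solvable because $(K_1\varphi)^\gamma=0$, and it leaves $(\psi_2)^\gamma$ free. The second is solvable provided that
\[
 (L_0-\Lambda_0)(\psi_2)^\gamma=\bigl(\Lambda_2-(K_2)^\gamma\bigr)\varphi .
\]
This can be arranged, since the right side is orthogonal to $\varphi^*$ and $L_0$ commutes with $f\mapsto f^\gamma$. The function $\psi=e^{\chi/2s}(\varphi+s^{-2}\psi_2+s^{-3}\psi_3)$ is then uniformly positive for large $s$, and
\[
 (L_{V,s\gamma+\sigma}-\Lambda_0-s^{-2}\Lambda_2)\psi=O(s^{-3})
\]
uniformly on $\T$. Pairing with the positive eigenfunction of the adjoint of $L_{V,s\gamma+\sigma}$ gives \eqref{eq:second}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariants} for \textup{(L)}]
Fix a line $\ell$, let $e=b_\ell/|b_\ell|$, and put $q=\wh V(0)+V_\ell$ and $\tilde q=\wh W(0)+W_\ell$. By \eqref{eq:Lambda} and Lemma~\ref{lem:first}, $\Lambda_q(\kappa e)=\Lambda_{\tilde q}(\kappa e)$ for all $\kappa\in\R$. The positive eigenfunction $\varphi$ of $L_{q,\kappa e}$ depends only on $y=e\cdot x$, and $e^{\kappa y}\varphi$ solves the Hill equation
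\begin{equation}
\label{eq:Hill}
 -f''+qf=Ef,\qquad E=\Lambda_q(\kappa e)-\kappa^2 .
\end{equation}
The Hill discriminant of $q$ at this energy is thus $2\cosh(2\pi\kappa/|b_\ell|)$, and the same holds for $\tilde q$. The two discriminants are entire functions which agree on an interval. Hence $q$ and $\tilde q$ have the same periodic spectrum.

Applying Lemma~\ref{lem:heat} on the circle for every $\ell$, we obtain (a) and (c). Note that in (c) the potential $W$ is a finite sum of smooth functions. Part (b) follows from the second claim of Lemma~\ref{lem:first}.

For (d), we may assume that $\wh V(0)=\wh W(0)=0$ and that $\omega=\gamma\in\Gamma$. Then $V^\gamma=q$ and $W^\gamma=\tilde q$. Take $\sigma=\kappa e$ in Lemma~\ref{lem:second}. The function $\rho=\varphi\varphi^*$ is the product of the two solutions $e^{\kappa y}\varphi$ and $e^{-\kappa y}\varphi^*$ of \eqref{eq:Hill}. It therefore satisfies $\rho'''=4(q-E)\rho'+2q'\rho$, that is,
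\[
 (4\kappa^2-\partial_y^2)\rho'=-2q'\rho-4\bigl(q-\Lambda_q(\kappa e)\bigr)\rho' .
\]
Since $\int\rho=1$, this gives $\|\rho'\|=O(\kappa^{-2})$, and then $4\kappa^2\rho'\to-2q'$ in $L^2$ as $\kappa\to\infty$. Hence $\kappa^2(\rho-1)\to-q/2$, and
\[
 \int\rho\,|\nabla\chi_\gamma|^2=\int|\nabla\chi_\gamma|^2-\frac{J_\gamma(V)}{2\kappa^2}+o(\kappa^{-2}).
\]
By \eqref{eq:second}, the left side is determined by $\Lambda_V$. The same computation applies to $W$, so $J_\gamma(W)=J_\gamma(V)$.
\end{proof}

\section{Invariants of a single fiber}
\label{sec:fiber}

A single spectrum determines only sums of the coefficients $A_j(V,\gamma)$ over lattice vectors of equal length. We first show how to separate these sums.

Let $\calL$ be a finite set of lines, and let $\calL^\gamma$ consist of those which are orthogonal to $\gamma$. Let $\calF_\calL$ be the complex span of the functions on $\Gamma\setminus\{0\}$ which, for some $\calL'\subset\calL$, vanish unless $\calL^\gamma=\calL'$ and otherwise equal
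\[
 \prod_{\mu=1}^p(b_{\ell_\mu}\cdot\gamma)^{-1},\qquad p\in\{0,2,4\},\quad \ell_\mu\in\calL\setminus\calL' .
\]
This space is finite dimensional. Each $D\in\calF_\calL$ is even, and $D(n\gamma)$ is a polynomial in $1/n$ for $n\geq1$. By \eqref{eq:A234}, if $V$ is smooth, $\wh V(0)=0$ and $\calL(V)\subset\calL$, then $A_j(V,\cdot)\in\calF_\calL$ for $j=2,3,4$.

We define $\calK$ to be the set of $k\in\T_*$ such that, for every finite $\calL$ and every $D\in\calF_\calL$,
\begin{equation}
\label{eq:separating}
 \sum_{|\gamma|=R}e^{ik\cdot\gamma}D(\gamma)=0\ \text{ for all }R>0
 \quad\Longrightarrow\quad D=0 .
\end{equation}

\begin{lemma}
\label{lem:separating}
The set $\calK$ has full measure. If $\Gamma$ has simple length spectrum, then $\calK=\T_*$.
\end{lemma}

\begin{proof}
If the length spectrum is simple, the hypothesis of \eqref{eq:separating} says that $\cos(k\cdot\gamma)D(\gamma)=0$ for all $\gamma$. For each $\gamma$, $\cos(nk\cdot\gamma)\neq0$ for infinitely many $n$. Thus the polynomial $D(n\gamma)$ in $1/n$ vanishes identically.

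In general, we may fix $\calL$, since there are countably many choices. In a basis of $\calF_\calL$, the hypothesis of \eqref{eq:separating} is a linear system whose coefficients are trigonometric polynomials in $k$. It suffices to show that some maximal minor is not identically zero. If all of them vanish, the system has a nonzero solution over the field of fractions. Clearing denominators, we obtain a solution which is a finite sum $\sum_{\alpha\in\Gamma}e^{ik\cdot\alpha}D_\alpha$, with $D_\alpha\in\calF_\calL$ not all zero. Comparing coefficients of $e^{ik\cdot\beta}$ gives
\[
 \sum_{\alpha':\,|\beta-\alpha'|=R}D_{\alpha'}(\beta-\alpha')=0,\qquad\beta\in\Gamma,\ R>0 .
\]
Fix $\alpha$ and $\gamma\neq0$, and take $\beta=\alpha+n\gamma$ and $R=n|\gamma|$. For $\alpha'\neq\alpha$, the equality $|n\gamma+\alpha-\alpha'|=n|\gamma|$ holds for at most one $n$. Hence $D_\alpha(n\gamma)=0$ for all large $n$, and so $D_\alpha(\gamma)=0$. This is a contradiction.
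\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariants} for \textup{(F)}]
Lemma~\ref{lem:heat} gives (a), together with the smoothness and the Sobolev bounds in (c). For (b), note that the products $|f|^2$ with $\|f\|_{H^1}\leq1$ form a precompact subset of $L^1$. If $W_j\to W$ weak-$*$, then $\int(W_j-W)|f|^2\to0$ uniformly over these $f$. The min--max principle gives $E_n(W_j,k)\to E_n(W,k)$, and hence $W\sim V$.

Now let $V$ be a trigonometric polynomial and $W\sim V$. We may assume that $\wh V(0)=\wh W(0)=0$. Hadamard's construction \cite[Section~17.4]{Ho} has the same transport coefficients as the heat expansion. As in \cite{ERT1}, it shows that the singularity at $t=R>0$ of the trace of $\cos\bigl(t\sqrt{H_V(k)}\bigr)$ has the expansion
\[
 \sum_{j\geq0}F_j(t,R)\sum_{|\gamma|=R}e^{ik\cdot\gamma}A_j(V,\gamma).
\]
Here $F_j$ is a universal nonzero multiple of $t\,x_+^{a}/\Gamma(a+1)$ evaluated at $x=t^2-R^2$, with $a=j-\frac{d+1}2$. These distributions are singular at $t=R$, with strictly decreasing orders. Together with Lemma~\ref{lem:heat}, this gives
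\begin{equation}
\label{eq:shells}
 \sum_{|\gamma|=R}e^{ik\cdot\gamma}\bigl(A_j(V,\gamma)-A_j(W,\gamma)\bigr)=0,\qquad R\geq0,\ j\geq0 .
\end{equation}

We claim that $\calL(W)$ is finite. Let $\pi_\ell$ be the orthogonal projection onto $\ell^\perp$. The dual lattice of $\Gamma\cap\ell^\perp$ is $\pi_\ell\Gamma^*$, so Poisson summation gives
\[
 \sum_{\gamma\in\Gamma}e^{ik\cdot\gamma}e^{-|\gamma|^2/4t}\|W^\gamma\|^2
 =(4\pi t)^{\frac{d-1}2}\sum_\ell\frac{\|W_\ell\|^2}{\covol(\Gamma\cap\ell^\perp)}
 \sum_{\eta\in\pi_\ell\Gamma^*}e^{-t|\pi_\ell k+\eta|^2}.
\]
By \eqref{eq:shells} with $j=2$, the left side is the same for $V$ and $W$. The double sum on the right is the Laplace transform of a positive measure, which is therefore also the same. For $V$, this measure has locally finite support. Hence all the numbers $|\pi_\ell k+\eta|^2$, with $\ell\in\calL(W)$ and $\eta\in\pi_\ell\Gamma^*$, lie in one locally finite set.

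If $\calL(W)$ were infinite, the covolume of $\pi_\ell\Gamma^*$ would tend to zero along $\calL(W)$. Minkowski's theorem would give nonzero vectors $v_\ell\in\pi_\ell\Gamma^*$ with $v_\ell\to0$. The three numbers $|\pi_\ell k+jv_\ell|^2$, $j=0,\pm1$, are bounded, are not all equal, and differ by $O(|v_\ell|)$. This is impossible, and the claim follows.

Take $\calL=\calL(V)\cup\calL(W)$. By \eqref{eq:separating} and \eqref{eq:shells}, $A_j(V,\gamma)=A_j(W,\gamma)$ for $j=2,3,4$ and all $\gamma$. Given $\ell\in\calL$, choose $\gamma$ with $\calL^\gamma=\{\ell\}$, and replace $\gamma$ by $n\gamma$ in \eqref{eq:A234}. The terms independent of $n$ give the identities in (c). The coefficient of $n^{-2}$ in $A_4$ gives (d).
\end{proof}

\section{Perturbation by short waves}
\label{sec:waves}

Let $S=-S$ be a finite subset of $\Gamma^*\setminus\{0\}$. Let $\calT_S$ be the space of real trigonometric polynomials with frequencies in $S\cup\{0\}$, and let $\calL_S$ be the set of lines meeting $S$. Since $d\geq2$, we can choose $u\in\Gamma^*$ which is neither parallel nor orthogonal to any element of $S$. We then choose $\omega_0\perp u$ which is orthogonal to no element of $S$, and put
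\[
 w(a)=\frac{a\cdot u}{(a\cdot\omega_0)^2},\qquad a\in\Gamma^*\setminus\omega_0^\perp .
\]
The function $w$ is odd and does not vanish on $S$.

A \emph{probe} is a finite set $F\subset\Gamma^*$ together with numbers $z=(z_p)_{p\in F}$ of modulus one, such that the numbers $p\cdot\omega_0$, $p\in F$, are nonzero and distinct. Fix an integer $N\geq2$. To a probe and a large integer $n$ we associate the perturbation
\begin{equation}
\label{eq:Pn}
 P_n(x)=2\eps\sum_{p\in F}\Re\bigl(z_pe^{ih_p\cdot x}\bigr),\qquad h_p=nu+p,\quad\eps=n^{-N}.
\end{equation}
It is bounded in $C^N$ and tends to zero in $C^{N-1}$. For a potential $V$ and $p\in F$, define
\begin{equation}
\label{eq:interference}
 \calJ_p(V,z)=\sum_{p'\in F\setminus\{p\}}w(p-p')\Re\bigl(\wh V(p-p')\,z_{p'}\overline{z_p}\bigr).
\end{equation}

\begin{proposition}
\label{prop:waves}
Suppose that, along a sequence of integers $n\to\infty$, we have $U_n\to U$ in $\calT_S$ and
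\[
 W_n\sim U_n+P_n,\qquad\|W_n\|_\infty\leq M,\qquad W_n\to W\ \text{ in }L^2 .
\]
Then there are numbers $z'_p$ of modulus one such that
\begin{equation}
\label{eq:limit-identity}
 \calJ_p(W,z')=\calJ_p(U,z)\qquad\text{for all }p\in F .
\end{equation}
\end{proposition}

\begin{proof}
Write $V_n=U_n+P_n$ and $\ell_p=\R h_p$. No element of $F$, and no difference of two distinct elements, is parallel to $u$. We have $\ell_p\to\R u$ and $h_p\wedge h_{p'}=nu\wedge(p'-p)+p\wedge p'$. For large $n$, the lines $\ell_p$ are therefore distinct and do not belong to $\calL_S$. If $h_p=jb_{\ell_p}$, then $j\,u\wedge b_{\ell_p}=u\wedge p\neq0$ in the lattice $\bigwedge^2\Gamma^*$, so $j$ is bounded. Thus
\begin{equation}
\label{eq:long}
 |b_{\ell_p}|\geq cn .
\end{equation}
By Proposition~\ref{prop:invariants}(c), the only nonzero components of $W_n$ are on the lines $\ell_p$ and on $\calL_S$. The latter components are bounded in $H^N$.

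\vspace{1mm}
\noindent\textbf{Step 1: the waves are present in $W_n$.}
Fix $p$, and let $q=(V_n)_{\ell_p}$, $\tilde q=(W_n)_{\ell_p}$ and $\kappa=|h_p|$. Then $q''=-\kappa^2q$ and $\|\tilde q\|^2=\|q\|^2=2\eps^2$. Since $\tilde q$ has mean zero, \eqref{eq:long} gives $\|\tilde q\|_\infty\leq Cn^{-1}\|\tilde q'\|$. The identity $I_1(\tilde q)=I_1(q)$ then implies $\|\tilde q'\|\leq Cn\eps$, and so $\|\tilde q\|_\infty\leq C\eps$. Using this in the identities for $I_1$ and $I_2$, we find
\[
 \|\tilde q'\|^2=\kappa^2\|q\|^2+O(\eps^3),\qquad
 \|\tilde q''\|^2=\kappa^4\|q\|^2+O(n^2\eps^3).
\]
Consequently $\|\tilde q''+\kappa^2\tilde q\|^2=O(n^2\eps^3)$. Every frequency $\xi\neq\pm h_p$ on $\ell_p$ satisfies $\bigl||\xi|^2-\kappa^2\bigr|\geq|b_{\ell_p}|^2$. Hence
\begin{equation}
\label{eq:wave-present}
 (W_n)_{\ell_p}=2\eps\Re\bigl(z'_{p,n}e^{ih_p\cdot x}\bigr)+O_{L^2}(\eps^{3/2}),\qquad|z'_{p,n}|\to1 .
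\end{equation}
Passing to a subsequence, we may assume that $z'_{p,n}\to z'_p$ for every $p$.

\vspace{1mm}
\noindent\textbf{Step 2: the cubic invariant.}
Fix $p$, and let $\omega$ be the orthogonal projection of $\omega_0$ onto $h_p^\perp$. Then $\omega=\omega_0+O(n^{-1})$, and for $p'\neq p$,
\[
 h_{p'}\cdot\omega=(p'-p)\cdot\omega\to(p'-p)\cdot\omega_0\neq0 .
\]
Thus $\omega$ is admissible for $\ell_p$ when $n$ is large. Consider the terms of \eqref{eq:J} for $J_{\ell_p,\omega}(W_n)$. The weight of a term is $O(n^j)$, where $j$ is the number of the lines $\ell',\ell''$ which are not in $\calL_S$. Terms with $\ell'=\ell''$ vanish. If $\ell'\neq\ell''$, then $\|f_{\ell'}g_{\ell''}\|=\|f_{\ell'}\|\,\|g_{\ell''}\|$, so each triple integral is at most the product of the three $L^2$ norms. There are three cases.

\emph{Case 1: neither line is in $\calL_S$.} The term is $O(n^2\eps^3)=o(n\eps^2)$.

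\emph{Case 2: both lines are in $\calL_S$.} The product $(W_n)_{\ell'}(W_n)_{\ell''}$ is bounded in $H^N$. By \eqref{eq:long}, all frequencies of $(W_n)_{\ell_p}$ have length at least $cn$. The term is $O(\eps n^{-N})=o(n\eps^2)$.

\emph{Case 3: $\ell'=\ell_{p'}$ and $\ell''\in\calL_S$, or the reverse.} Write $G=(W_n)_{\ell''}$. By \eqref{eq:wave-present}, the triple integral is
\[
 2\eps^2\Re\bigl(\wh G(p-p')\,z'_{p',n}\overline{z'_{p,n}}\bigr)
 +O\bigl(\eps^2|\wh G(h_p+h_{p'})|\bigr)+O(\eps^{5/2}).
\]
Both errors are $o(\eps^2)$. The main term vanishes unless $p-p'\in\ell''$, and then the weight is
\[
 \frac{h_{p'}\cdot(p-p')}{(h_{p'}\cdot\omega)\,((p-p')\cdot\omega)}=-n\bigl(w(p-p')+o(1)\bigr).
\]

If $p-p'$ lies on no line of $\calL_S$, then $\wh W_n(p-p')=0$ for large $n$, by \eqref{eq:long}. Adding the three cases, we obtain
\[
 J_{\ell_p,\omega}(W_n)=-4n\eps^2\bigl(\calJ_p(W,z')+o(1)\bigr).
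\]
The same computation gives $J_{\ell_p,\omega}(V_n)=-4n\eps^2(\calJ_p(U,z)+o(1))$. These two quantities are equal by Proposition~\ref{prop:invariants}(d), which proves \eqref{eq:limit-identity}.
\end{proof}

\section{Recovery of the Fourier phases}
\label{sec:phases}

We say that $U,W\in\calT_S$ \emph{match on $S$} if
\begin{equation}
\label{eq:match}
 \wh W(0)=\wh U(0),\qquad|\wh W(a)|=|\wh U(a)|,\qquad B_W(\xi,\eta)=B_U(\xi,\eta)
\end{equation}
whenever $a,\xi,\eta,\xi+\eta\in S$, where $B$ is defined by \eqref{eq:triple}. We call $U$ \emph{determined on $S$} if every $W\in\calT_S$ which matches it satisfies $W\simeq U$. The first lemma produces such potentials.

\begin{lemma}
\label{lem:reference}
For every finite symmetric $S_0\subset\Gamma^*\setminus\{0\}$, there are a finite symmetric set $S\supset S_0$ and $Q\in\calT_S$ such that $U_0+\delta Q$ is determined on $S$ for all $U_0\in\calT_{S_0}$ and $\delta>0$.
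\end{lemma}

\begin{proof}
Since $d\geq2$, the lattice $\Gamma^*$ has a basis $e_1,\dots,e_d$ of vectors longer than all the elements of $S_0$. Let $|\cdot|_\infty$ be the maximum norm in this basis, and choose an integer $\nu\geq1$ with $|a|_\infty\leq\nu$ on $S_0$. Put $c=10\nu e_1$ and
\[
 \calP=\{p\in\Gamma^*:|p-c|_\infty\leq2\nu\}\cup\{je_1:1\leq j\leq8\nu\}\cup\{e_2,\dots,e_d\}.
\]
The sets $S_0$, $\calP$ and $-\calP$ are disjoint. Let $S$ be their union. Let $Q$ be the real trigonometric polynomial with frequencies in $\pm\calP$ such that $\wh Q(c)=i$ and $\wh Q=1$ on $\calP\setminus\{c\}$.

Suppose that $W$ matches $U=U_0+\delta Q$. After translating $W$, we have $\wh W(e_j)=\delta$ for all $j$. If $p$ and $p+e_j$ belong to $\calP\setminus\{c\}$, then $B_W(p,e_j)=\delta^3$, which forces $\wh W(p+e_j)=\wh W(p)$. As $d\geq2$, every point of $\calP\setminus\{c,e_2,\dots,e_d\}$ is joined to $e_1$ by such steps. Thus $\wh W=\delta$ on $\calP\setminus\{c\}$.

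Next, $B_W(c,e_1)=0$ gives $\wh W(c)=\pm i\delta$. Replacing $W(x)$ by $W(-x)$ conjugates the Fourier coefficients, so we may assume that $\wh W(c)=i\delta$. For $a\in S_0$ we now have
\[
 B_W(c+a,a)=\delta^2\Re\wh W(a),\qquad B_W(c,a)=-\delta^2\Im\wh W(a),
\]
and the same formulas hold for $U$. Hence $W=U$.
\end{proof}

Define
\[
 \dist(V,W)=\min_{x_0,\pm}\|W-V(\pm\,\cdot+x_0)\| .
\]
This function is continuous on $L^2\times L^2$, and it vanishes exactly when $W\simeq V$. For $M\geq1$, let
\begin{equation}
\label{eq:OM}
 \calO_M=\bigl\{V\in\calX:\dist(V,W)<1/M\text{ for all }W\sim V\text{ with }\|W\|_\infty\leq M\bigr\}.
\end{equation}

\begin{proposition}
\label{prop:dense}
Let $\calC\subset\calT_S$ be a compact set whose elements are determined on $S$, and let $M\geq1$, $N\geq2$. There are real trigonometric polynomials $P$, arbitrarily small in $C^{N-1}$, such that $\calC+P\subset\calO_M$.
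\end{proposition}

\begin{proof}
\textbf{Step 1: the probes.}
For each $m\geq1$ we build a probe $F_m$ from the following blocks, where $\theta,\theta_1,\theta_2$ run over all $m$-th roots of unity:
\begin{itemize}
\item for each $a\in S$ and each $\theta$, a pair $(v,v+a)$ with $z=(1,\theta)$;
\item for each $\xi,\eta\in S$ with $\xi+\eta\in S$ and each $\theta_1,\theta_2$, a triple $(v,v+\xi,v+\xi+\eta)$ with $z=(1,\theta_1,\theta_1\theta_2)$.
\end{itemize}
We choose the base points $v\in\Gamma^*$ one block at a time. We require that no point is orthogonal to $\omega_0$, and that the difference of two points from different blocks is neither orthogonal to $\omega_0$ nor on a line of $\calL_S$. Each choice has to avoid only finitely many proper affine subspaces. Differences within a block belong to $S$, so $F_m$ is a probe. Let $P_{m,n}$ be the corresponding perturbation \eqref{eq:Pn}.

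It suffices to find $m$ such that $\calC+P_{m,n}\subset\calO_M$ for all large $n$. Suppose that there is none. Then for every $m$ and infinitely many $n$, there are $U_{m,n}\in\calC$ and $W_{m,n}\sim U_{m,n}+P_{m,n}$ with
\[
 \|W_{m,n}\|_\infty\leq M,\qquad\dist(U_{m,n}+P_{m,n},W_{m,n})\geq1/M .
\]
By Proposition~\ref{prop:invariants}(b), we can pass to limits $(U_m,W_m)$ along a subsequence of $n$, with $W_m\sim U_m$. We can then pass to a limit $(U,W)$ along a subsequence of $m$. We obtain
\begin{equation}
\label{eq:counter}
 U\in\calC,\qquad W\sim U,\qquad\dist(U,W)\geq1/M .
\end{equation}

Each pair $(U_m,W_m)$ satisfies \eqref{eq:limit-identity} for the probe $F_m$. Since $\calL(W_m)=\calL(U_m)\subset\calL_S$, only points $p'$ in the block of $p$ contribute to \eqref{eq:interference}. As $m\to\infty$, the roots of unity approximate every point of the unit circle. By compactness of the circle, we conclude that for every pair or triple as above, with \emph{arbitrary} unimodular $z$, there is a unimodular $z'$ such that $\calJ_p(W,z')=\calJ_p(U,z)$ at each point $p$ of that block.

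\vspace{1mm}
\noindent\textbf{Step 2: the moduli.}
Take a pair, and $p=v+a$. For every unimodular $\theta$ there is a unimodular $\theta'$ with
\[
 w(a)\Re\bigl(\overline{\theta'}\,\wh W(a)\bigr)=w(a)\Re\bigl(\overline\theta\,\wh U(a)\bigr).
\]
Choosing $\theta$ to be the phase of $\wh U(a)$, we get $|\wh W(a)|\geq|\wh U(a)|$ for all $a\in S$. On the other hand, $\wh W(0)=\wh U(0)$ and $\|W\|=\|U\|$. By Parseval's identity, $W\in\calT_S$ and $|\wh W|=|\wh U|$.

\vspace{1mm}
\noindent\textbf{Step 3: the triple products.}
Let $\xi,\eta,\xi+\eta\in S$. If $\wh U(\xi)\wh U(\eta)=0$, then $B_W(\xi,\eta)=B_U(\xi,\eta)=0$ by Step 2. Otherwise, consider the corresponding triple. At its middle and last points, \eqref{eq:interference} takes the values
\begin{align}
 &w(\xi)\Re\bigl(\overline{\theta_1}\,\wh U(\xi)\bigr)-w(\eta)\Re\bigl(\overline{\theta_2}\,\wh U(\eta)\bigr),\label{eq:middle}\\
 &w(\eta)\Re\bigl(\overline{\theta_2}\,\wh U(\eta)\bigr)+w(\xi+\eta)\Re\bigl(\overline{\theta_1\theta_2}\,\wh U(\xi+\eta)\bigr).\label{eq:last}
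\end{align}
By Step 1, there are unimodular $\theta_1',\theta_2'$ such that neither value changes when $(U,\theta_1,\theta_2)$ is replaced by $(W,\theta_1',\theta_2')$. Choose
\[
 \theta_1=s_1\frac{\wh U(\xi)}{|\wh U(\xi)|},\qquad\theta_2=s_2\frac{\wh U(\eta)}{|\wh U(\eta)|},
 \qquad s_1=\sgn w(\xi),\quad s_2=-\sgn w(\eta).
\]
Then \eqref{eq:middle} equals $|w(\xi)\wh U(\xi)|+|w(\eta)\wh U(\eta)|$. By Step 2, this is also the largest value that \eqref{eq:middle} can take for $W$, and it is attained only when
\[
 \theta_1'=s_1\frac{\wh W(\xi)}{|\wh W(\xi)|},\qquad\theta_2'=s_2\frac{\wh W(\eta)}{|\wh W(\eta)|}.
\]
The first terms of \eqref{eq:last} for $U$ and $W$ are therefore equal. Equality of the second terms reads $B_W(\xi,\eta)=B_U(\xi,\eta)$.

Thus $W$ matches $U$ on $S$. Since $U$ is determined on $S$, we get $W\simeq U$, contradicting \eqref{eq:counter}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
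\label{sec:proof}

\begin{proposition}
\label{prop:open-dense}
The set $\calO_M$ is open in $\calX$. For every compact metric space $Z$, the set of $f\in C(Z,\calX)$ with $f(Z)\subset\calO_M$ is open and dense.
\end{proposition}

\begin{proof}
Let $V_j\notin\calO_M$ and $V_j\to V$ in $\calX$. Choose $W_j\sim V_j$ with $\|W_j\|_\infty\leq M$ and $\dist(V_j,W_j)\geq1/M$. By Proposition~\ref{prop:invariants}(b), a subsequence converges to some $W\sim V$ with $\|W\|_\infty\leq M$ and $\dist(V,W)\geq1/M$. Hence $\calO_M$ is open. Since $Z$ is compact, the set of families is open as well.

For density, it is enough to approximate a given $f$ uniformly on $Z$ in the $C^s$ norm, for each finite $s\leq r$. Fej\'er means converge in $C^s$ uniformly on the compact set $f(Z)$, so we may assume that $f(Z)\subset\calT_{S_0}$ for some $S_0$. Let $S$ and $Q$ be given by Lemma~\ref{lem:reference}, and let $\delta>0$ be small. Proposition~\ref{prop:dense}, applied to $\calC=f(Z)+\delta Q$ with $N=s+2$, gives $P$ arbitrarily small in $C^s$ such that the family $f+\delta Q+P$ takes its values in $\calO_M$.
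\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\calG=\bigcap_{M\in\mathbb N}\calO_M$ for the relation (L), and let $\calG_k$ be the same intersection for the relation (F). The set $\calK$ has the stated properties by Lemma~\ref{lem:separating}. Proposition~\ref{prop:open-dense} gives part~(iii). Taking $Z$ to be a point, we see that $\calG$ and $\calG_k$ are residual.

Let $V$ belong to one of these sets, and let $W\sim V$ for the corresponding relation. Then $\dist(V,W)<1/M$ for every $M\geq\|W\|_\infty$. Hence $W\simeq V$, which proves parts~(i) and~(ii).
\end{proof}

\begin{remark}
\label{rem:edges}
Let $V\in\calG$, and suppose that the complex Bloch varieties of $V$ and $W$ are irreducible modulo $\Gamma^*$. For irreducibility theorems, see Kn\"orrer--Trubowitz \cite{KT} when $d=2$ and Liu \cite{Liu} in arbitrary dimension. If any band function of $W$ agrees with any band function of $V$ on a nonempty open set, then the two varieties share an open piece, and so they coincide. Their lowest real branches then agree, and $W\simeq V$ by Theorem~\ref{thm:main}(i). In particular, the Taylor series of the band function at any gap edge attained by a simple eigenvalue determines $V$ among such potentials, up to \eqref{eq:congruent}.
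\end{remark}

\end{document}
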